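\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title[Everywhere regularity of CR maps]{Everywhere regularity of CR maps between strictly pseudoconvex hypersurfaces: the sharp range of codimensions}
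\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a CR map between smooth strictly pseudoconvex hypersurfaces of $\C^N$ and $\C^{N'}$, where $2\le N\le N'<2N$, is smooth at every point as soon as it is H\"older continuous with an exponent greater than $1/2$. The bound on $N'$ is optimal: for $N'\ge 2N$, every closed nowhere dense subset of the sphere is the singular support of a CR embedding, of any prescribed finite smoothness, into a smooth strictly convex hypersurface. As an application, we obtain a version of Fefferman's theorem for proper holomorphic maps in positive codimension.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the following question. Let $M\subset\C^N$ and $M'\subset\C^{N'}$, $2\le N\le N'$, be smooth strictly pseudoconvex hypersurfaces, and let $h\colon M\to M'$ be a CR map with some initial regularity. Is $h$ smooth at \emph{every} point? Here smooth means $C^\infty$, and a continuous map is called CR if its components satisfy the tangential Cauchy--Riemann equations in the sense of distributions.

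For $N'=N$ the answer is positive. This goes back to Fefferman \cite{Fe}, and Pinchuk and Tsyganov \cite{PT} showed that continuity of $h$ is enough. Already for $N'=N+1$ continuity is not enough, by examples of Dor \cite{Do} and Hakim \cite{Ha}. The general theory in positive codimension was developed by Forstneri\v c \cite{Fo} and Huang \cite{Hu94} in the real-analytic category, and by Berhanu and Xiao \cite{BX} in the smooth one. It yields that a map of class $C^{N'-N+1}$ is smooth on a dense open subset of $M$. Lamel and Mir \cite{LM} extended this to targets of finite type, and Greilhuber and Lamel \cite{GL} to many targets carrying a Levi foliation. These theorems have two limitations in common: the initial regularity grows with the codimension, and there remains a closed nowhere dense set about which nothing is said.

Regularity at every point has been obtained under additional hypotheses. It holds for maps of class $C^{N'-N+1}$ between spheres \cite{Fo,CS}, and in small codimension even for $C^2$ maps between spheres \cite{Hu99,HJ}. It also holds if the map is finitely nondegenerate everywhere \cite{La}, which is automatic for certain Levi-degenerate targets \cite{KLX,Xi}, but not for strictly pseudoconvex ones. Finally, Pinchuk and Sukhov \cite{PS} proved everywhere analyticity if $M$ and $M'$ are real-analytic, $N'<2N$, and $h$ is already known to be $C^\infty$. Our first main theorem removes both limitations whenever the codimension is smaller than $N$.

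\begin{thm}\label{thm:main}
Let $M\subset\C^N$ and $M'\subset\C^{N'}$ be smooth strictly pseudoconvex hypersurfaces with $2\le N\le N'<2N$. Then every CR map $h\colon M\to M'$ which is locally H\"older continuous with an exponent greater than $1/2$ is smooth on all of $M$.
\end{thm}

In particular, every $C^1$ CR map in this range is smooth. As far as we know, the conclusion is new even for $N'=N+1$ and maps of class $C^k$ with $k$ large. Our second main theorem shows that for all remaining values of $N'$ the answer to our question is negative, whatever finite regularity is imposed.

\begin{thm}\label{thm:sing}
Let $N\ge2$, $N'\ge 2N$ and $k\ge1$, and let $E\subset\partial\B^N$ be closed and nowhere dense. Then there are a smoothly bounded strictly convex domain $\Omega'\subset\C^{N'}$, arbitrarily close to the unit ball in the $C^\infty$ topology, and a proper holomorphic map $H\colon\B^N\to\Omega'$ which extends to a $C^k$ embedding of $\overline{\B^N}$, such that $H|_{\partial\B^N}$ is smooth outside $E$ and is not of class $C^{k+1}$ near any point of $E$.
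\end{thm}

Thus for $N'\ge 2N$ the conclusion of generic smoothness in \cite{BX,LM} is exactly the right one, and the singular set can have almost full measure. An isolated singularity appears in an example of Kossovskiy, Lamel and Xiao \cite{KLX}, but there the target is Levi-degenerate at the image point.

Theorem~\ref{thm:main} has the following consequences.

\begin{cor}\label{cor:proper}
Let $\Omega\subset\C^N$ and $\Omega'\subset\C^{N'}$, $2\le N\le N'<2N$, be bounded strictly pseudoconvex domains with smooth boundaries. Every proper holomorphic map $\Omega\to\Omega'$ which is H\"older continuous with an exponent greater than $1/2$ extends smoothly to $\overline\Omega$.
\end{cor}

\begin{cor}\label{cor:analytic}
If the hypersurfaces in Theorem~\ref{thm:main} are real-analytic, then $h$ extends holomorphically to a neighborhood of $M$. If they are spheres, then $h$ is rational.
\end{cor}

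Let us describe the proof of Theorem~\ref{thm:main}. At a singular point, $h$ has a finite order of regularity $\sigma$. We rescale $h$, subtract a Taylor polynomial and normalize the remainder. In the limit we obtain a nonpolynomial holomorphic map $\psi$ from the Siegel domain to $\C^{N'-N}$, whose squared norm satisfies linear differential equations on the boundary. No nondegeneracy of $h$ is needed for this. We then prove Liouville theorems which say that such a map needs at least $N$ components. The cases $\sigma<2$, $\sigma=2$ and $\sigma>2$ require different arguments. With $N$ components, an automorphism of the ball has constant norm on the boundary, and Theorem~\ref{thm:sing} is proved by superposing such automorphisms.

\begin{rem}
Several ideas are adapted from earlier work. Nonisotropic scaling is Pinchuk's method (see \cite{PT}), and deducing regularity from a Liouville theorem for normalized remainders follows Simon's proof of the Schauder estimates \cite{Si}. Our rationality argument is modeled on \cite{Fo}, and our dimension counts for hyperplanes on Faran \cite{Fa}. The Hermitian form $X$ in Section~\ref{ss:low} is a linearized version of the difference of Bergman metrics studied in \cite{CaM,YZ}, and the range $N'<2N$ also occurs in the rigidity theorem of Cao and Mok \cite{CaM}.
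\end{rem}

\begin{rem}
By \cite{Do,Ha}, some hypothesis beyond continuity is needed in Theorem~\ref{thm:main}. We do not claim that the exponent $1/2$ is optimal.
\end{rem}

\section{Preliminaries}

\subsection{The Heisenberg hypersurface}
Put $n=N-1$, and write $Z=(z,w)\in\C^n\times\C$, $\bi=(0,i)$, $a\cdot b=\sum a_kb_k$ and $\langle a,b\rangle=a\cdot\bar b$. Let
\[
y=\im w-|z|^2,\qquad \U=\{y>0\},\qquad \HH=\partial\U .
\]
We denote by $\cO_c$ the space of functions holomorphic on $\U$ and continuous on $\overline\U$. On $\HH$ we use the coordinates $z$ and $t=\re w$ and the commuting vector fields $L_k=\partial_{z_k}+i\bar z_k\partial_t$, whose conjugates span the CR bundle. The variables $z,\bar z$ have weight $1$, and $w,\bar w,t$ have weight $2$. The weight of a derivative $\partial^\gamma$ is denoted by $[\gamma]$, and $\cR=\C[z,\bar z,t]$.

The Segre variety of $W=(\bar\zeta,\bar\omega)$ is the hyperplane $Q_W=\{w=\omega+2iz\cdot\zeta\}$. It meets $\U$ exactly if $W\notin\overline\U$. The assignment $W\mapsto Q_W$ extends to a bijection between points and hyperplanes of $\PP^N$ which takes lines to pencils. If $W\in Q_W$, then either $Q_W$ is the hyperplane at infinity, or $W\in\HH$ and $Q_W\cap\overline\U=\{W\}$.

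Let $\A_k$ be the space of distributions on $\HH$ annihilated by all $\bar L^\beta$ with $|\beta|>k$, and let $\A=\bigcup_k\A_k$. Each $\A_k$ is closed under limits of distributions. The space $\A$ is an $\cR$-module which contains $\cR$ and is stable under the $L_k$. Since $\bar L_k\bar z_l=\delta_{kl}$, every $u\in\A_k$ has a unique expansion $u=\sum_{|\beta|\le k}\bar z^\beta u_\beta$ with CR distributions $u_\beta$, which are obtained from $u$ by fixed differential operators. By Lewy's extension theorem and the continuity principle, each $u_\beta$ is the boundary value of a holomorphic function on $\U$, smooth up to any open set on which $u$ is smooth (see \cite[Chapter VII]{BER}). We identify $u$ with
\[
u(Z,\zeta)=\sum\zeta^\beta u_\beta(Z)\in\cO(\U)[\zeta].
\]
Then $L_k$ acts as $\partial_{z_k}+2i\zeta_k\partial_w$, that is, by differentiation along Segre varieties. There is a test function $\kappa_k$ such that
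\begin{equation}\label{eq:eval}
u(\bi,0)=\int_\HH u\,\kappa_k\qquad\text{for all }u\in\A_k .
\end{equation}
Indeed, $u_0(\bi)$ is obtained by averaging $u_0$ over the spheres $|z|^2=\im w$ with $w$ fixed, and then over $w$ against a radial bump function centered at $i$.

We shall often use \emph{boundary uniqueness}: if $G\in\cO(\U)[\zeta]$ and $G(Z,\bar z)\to0$ as $Z$ approaches a nonempty open subset of $\HH$, then $G=0$. To see this, fix $z$, apply the one-variable uniqueness theorem in $w$, and then polarize.

\begin{lem}\label{lem:hyper}
Let $S$ be a two-dimensional complex submanifold of the space of hyperplanes meeting $\U$. If $f\in\cO(\U)$ is a polynomial of degree at most $D$ on each member of $S$, then $f$ is a polynomial. In particular, $f\in\cO_c$ is a polynomial if $\bar f\in\A$.
\end{lem}

\begin{proof}
The hyperplanes containing a given line form a linear subspace of codimension two in the dual projective space. For $Q\in S$ and a generic line in $Q$ meeting $\U$, this subspace is transversal to $S$ at $Q$. Hence every nearby line lies in a member of $S$. Thus $\partial_v^{D+1}f(Z)=0$ for an open set of pairs $(Z,v)$, and so for all of them. If $\bar f\in\A_D$, then $L^\alpha f=0$ for $|\alpha|>D$, and the first part applies.
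\end{proof}

\begin{lem}\label{lem:rat}
If $\xi$ belongs to the field of fractions of $\cO(\U)[\zeta]$ and $L_k\xi=0$ for all $k$, then $\xi=\Xi(\zeta,w-2iz\cdot\zeta)$ for a rational function $\Xi$.
\end{lem}

\begin{proof}
Near a generic point the formula holds with a holomorphic germ $\Xi(\zeta,\omega)$. This germ is rational on the hyperplane $\omega=w-2iz\cdot\zeta$ for each $Z$ in an open set. It is therefore rational on an open set of lines, and so separately rational in suitable linear coordinates. Separately rational germs are rational \cite[Chapter IX]{BM}.
\end{proof}

\subsection{The order of regularity}\label{ss:sigma}
Let $M$ be a smooth strictly pseudoconvex hypersurface through $0$. Choose coordinates in which its pseudoconvex side is, near $0$,
\[
\Omega=\{\delta>0\},\qquad\delta=\im w-\phi(z,\re w),
\]
where $d\phi(0)=0$ and $\phi(z,0)=|z|^2+O(|z|^3)$. For $p\in M$ let $w=\ell_p(z)$ be the equation of $T^c_pM$, and put
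\[
\Lambda_{p,r}(z,w)=p+(rz,\;r\ell_p(z)+r^2w).
\]
Then $r^{-2}\delta\circ\Lambda_{p,r}\to y$ in $C^\infty_{\rm loc}$ as $(p,r)\to(0,0)$. For $M=\HH$ these maps are compositions of Heisenberg translations and dilations, and we write $\Lambda^\HH_{p,r}$ where confusion is possible.

Let $f$ be a vector-valued map which, near $0$, is holomorphic on $\Omega$ and continuous on $\overline\Omega$. Its \emph{order of regularity} at $p\in M$ is
\[
\sigma(f,p)=\sup\{s\ge0: f\in C^{s/2}(\overline\Omega\cap O)\text{ for some neighborhood $O$ of }p\}.
\]
Fix an integer $K$ larger than all finite exponents under consideration, and set $\mu=\delta^K|\partial_w^Kf|$. Cauchy's estimates, integration along vertical segments and the Hardy--Littlewood lemma give the classical implications
\begin{equation}\label{eq:HL}
s<\sigma(f,0)\ \Longrightarrow\ \mu=O(\delta^{s/2})\text{ near }0\ \Longrightarrow\ s\le\sigma(f,0).
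\end{equation}

\begin{lem}\label{lem:basic}
For every compact $\cK\subset\U$ and every $\gamma$ there is $C$ such that, for $p\in M$ near $0$ and small $\varrho\ge r>0$,
\[
\sup_\cK|\partial^\gamma(f\circ\Lambda_{p,r})|\le C\Big(\frac r\varrho\Big)^{[\gamma]}+C\int_r^\varrho\Big(\frac r\tau\Big)^{[\gamma]}\mu^*(p,\tau)\,\frac{d\tau}\tau .
\]
Here $\mu^*(p,\tau)$ is the supremum of $\mu$ over $\{|Z-p|\le C\tau,\ \tau^2/C\le\delta\le C\tau^2\}$.
\end{lem}

\begin{proof}
Let $(z,w)\in\cK$ and $g=\partial^\gamma(f\circ\Lambda_{p,1})$. For $r\le\tau\le\varrho$ write
\[
(rz,\;r^2w+i(\tau^2-r^2))=(\tau z_\tau,\;\tau^2w_\tau).
\]
The points $(z_\tau,w_\tau)$ stay in a fixed compact subset of $\U$. Cauchy's estimates for $f\circ\Lambda_{p,\tau}$ show that at the displayed point
\[
|\partial_w^kg|\le C\tau^{-2k-[\gamma]}\quad(k<K),\qquad|\partial_w^Kg|\le C\tau^{-2K-[\gamma]}\mu^*(p,\tau).
\]
Now apply Taylor's formula along this vertical segment, starting from $\tau=\varrho$.
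\end{proof}

Keeping $\varrho$ fixed, we obtain for noninteger $s<\sigma(f,0)$ and $p$ near $0$ that
\begin{equation}\label{eq:deriv}
\sup_\cK|\partial^\gamma(f\circ\Lambda_{p,r})|\le Cr^{\min(s,[\gamma])}.
\end{equation}
This contains the well-known doubling of regularity in complex tangential directions \cite{St}. Namely, if $|\alpha|<\sigma(f,0)$, then the $\tau$-derivative of $\partial_z^\alpha(f\circ\Lambda_{p,1})(\tau\bi)$ has an integrable bound independent of $p$, so this function of $(p,\tau)$ extends continuously to $\tau=0$. For $M=\HH$ this means that $L^\alpha f(Z,\bar z)$ is continuous up to the boundary near $0$. If $\sigma(f,0)>1$, let $T_p$ be the matrix formed by the limits with $|\alpha|=1$. For $1<s<\min(\sigma(f,0),2)$ we then have
\begin{equation}\label{eq:first}
f\circ\Lambda_{p,r}=f(p)+rT_pz+O(r^s)
\end{equation}
on bounded subsets of $\Lambda_{p,r}^{-1}(\overline\Omega)$, uniformly for $p$ near $0$. On compact subsets of $\U$ this follows from \eqref{eq:deriv}, and the bound $|\partial_wf|\le C\delta^{s/2-1}$ carries it to the boundary.

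\section{Tangent maps}

\subsection{Blowing up at a singular point}
We keep the notation of Section~\ref{ss:sigma}.

\begin{prop}\label{prop:blow}
Suppose that $1<\sigma:=\sigma(f,0)<\infty$. Then there are $p_j\to0$ in $M$, $r_j\to0$, $\eps_j=r_j^{\sigma+o(1)}$ and holomorphic polynomial maps $P_j$ of weight at most $\sigma$ such that $\Lambda_j=\Lambda_{p_j,r_j}$ and
\[
\psi_j=\eps_j^{-1}(f\circ\Lambda_j-P_j)
\]
have the following properties.
\begin{enumerate}[\rm(a)]
\item There is a nonpolynomial map $\psi$ with components in $\cO_c$ such that $\psi_j(Z_j)\to\psi(Z)$ whenever $\Lambda_j^{-1}(\overline\Omega)\ni Z_j\to Z$.
\item As a polynomial in $(r_jz,r_j^2w)$, $P_j$ has coefficients of size $O(r_j^{-\eta})$ for every $\eta>0$. Those of weight $0$ and $1$ converge to $f(0)$ and $T_0$.
\item We have $\sigma(\psi,p)\ge\sigma$ for all $p\in\HH$. A linear combination of components of $\psi$ which is polynomial in $w$ is a polynomial of weight at most $\sigma$.
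\item On each compact subset of $\overline\U$, the map $\psi\circ\Lambda^\HH_{p,R}$ differs from a polynomial of weight at most $\sigma$ by $O(R^\sigma)$, uniformly in $p\in\HH$ and $R>0$.
\end{enumerate}
\end{prop}

We call $\psi$ a \emph{tangent map} of $f$ at $0$.

\begin{proof}
Let $\eta>0$ be small. By \eqref{eq:HL} there is a ball $O$ about $0$, of radius less than $\eta$, on which $\mu\le C\delta^{\sigma/2-\eta/4}$, while $\mu\delta^{-(\sigma+\eta)/2}$ is unbounded near $0$. Let $\chi$ be the distance to $\partial O$. For $\kappa>0$ the function
\[
\frac{\chi\mu}{\delta^{(\sigma+\eta)/2}+\kappa\,\delta^{(\sigma-\eta)/2}}
\]
attains its maximum over $O\cap\Omega$ at a point $Z_*=p+r^2\bi$ with $p\in M$. As $\kappa\to0$ the maximum tends to infinity, and hence $r\to0$. Put $\eps=\mu(Z_*)$. For small $\kappa$ we have $r^\eta\le\eta$ and
\[
r^{\sigma+\eta}\le\chi(Z_*)\eps\le\eps\le r^{\sigma-\eta},
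\]
so $\chi(Z_*)\ge r^{2\eta}$. Maximality now gives
\begin{equation}\label{eq:pick}
\mu(Z)\le2\eps\max_\pm\big(\delta(Z)/r^2\big)^{(\sigma\pm\eta)/2}\qquad\text{for }|Z-Z_*|\le r^{2\eta}/2 .
\end{equation}
Carrying this out for a sequence $\eta_j\to0$ defines $p_j,r_j,\eps_j$. Let $P_j$ be the Taylor polynomial of weight at most $\sigma$ of $f\circ\Lambda_j$ at $\bi$. Then (b) follows from \eqref{eq:deriv}.

Let $[\gamma]>\sigma$ and $R>0$, and let $p_j'\in M$ satisfy $\Lambda_j^{-1}(p_j')\to p\in\HH$. Lemma~\ref{lem:basic} with $\varrho=r_j^{3\eta_j}$, together with \eqref{eq:pick}, gives
\begin{equation}\label{eq:high}
\sup_\cK|\partial^\gamma(f\circ\Lambda_{p_j',Rr_j})|\le\eps_j\big(CR^\sigma+o(1)\big),
\end{equation}
with $C$ independent of $p$ and $R$. In particular, the derivatives of $\psi_j$ of weight greater than $\sigma$ are locally bounded on $\U$. The others vanish at $\bi$, so a subsequence of $(\psi_j)$ converges locally uniformly on $\U$ to a holomorphic map $\psi$.

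With $\delta_j=r_j^{-2}\delta\circ\Lambda_j$, \eqref{eq:pick} gives $|\partial_w^K\psi_j|\le C\delta_j^{1/2-K}$ on bounded sets. Integrating downwards from a compact subset of $\U$, we find $|\psi_j(Z+\tau\bi)-\psi_j(Z)|\le C\tau^{1/2}$ on bounded sets, up to the boundary. This proves the continuity and the convergence in (a).

Since $\Lambda_j^{-1}\circ\Lambda_{p_j',Rr_j}\to\Lambda^\HH_{p,R}$, \eqref{eq:high} yields
\[
\sup_\cK|\partial^\gamma(\psi\circ\Lambda^\HH_{p,R})|\le CR^\sigma\qquad([\gamma]>\sigma,\ p\in\HH,\ R>0).
\]
Thus $|\partial_w^K\psi|\le Cy^{\sigma/2-K}$, which gives the first part of (c). The argument just used for $\psi_j$ now gives (d). Moreover, for $[\gamma]>\sigma$ the derivative $\partial^\gamma\psi$ tends to zero along every vertical ray, which gives the second part of (c). Finally $|\partial_w^K\psi(\bi)|=1$, so $\psi$ is not a polynomial.
\end{proof}

\subsection{The equations satisfied by a tangent map}\label{ss:eq}
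Let $h$ be as in Theorem~\ref{thm:main} and nonconstant near $0\in M$. It extends holomorphically to $\Omega$ near $0$, and Cauchy's formula on vertical lines shows that $\sigma(h,0)>1$. Choose target coordinates such that $h(0)=0$ and $M'$ has the defining function
\[
\rho'=2\re Z'_{N'}+|Z'|^2+O(|Z'|^3).
\]
Let $e_{N'}$ be the last unit vector of $\C^{N'}$, and let $T_p$ be as in \eqref{eq:first} for $f=h$.

\begin{lem}\label{lem:transv}
We have $\rho'\circ h=O(\delta)$ near $0$, and $V:=\C e_{N'}+T_0(\C^n)$ has dimension $N$.
\end{lem}

\begin{proof}
The plurisubharmonic function $u=\rho'\circ h$ vanishes on $M$. By the maximum principle on the slices $w=\mathrm{const}$ it is nonpositive in $\Omega$ near $0$, and it is negative there because $h$ is not constant. Let $\mathcal H_p$ be the complex Hessian of $\rho'$ at $h(p)$. Expanding $\rho'$ to second order at $h(p)$ and using \eqref{eq:first}, we get
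\[
r^{-2}u\circ\Lambda_{p,r}=(\text{pluriharmonic})+\mathcal H_p(T_pz,T_pz)+o(1).
\]
For a unit vector $v\in\C^n$, the line $\bi+\C v$ cuts out of $\Lambda_{p,r}^{-1}(\Omega)$ a domain close to the unit disc, on whose boundary the left side vanishes. Applying the maximum principle to the pluriharmonic term, we obtain $r^{-2}u(p+r^2\bi)\to-|T_0v|^2$ as $(p,r)\to(0,0)$. This proves the first claim, and the Hopf lemma shows that $T_0$ is injective. The last row of $T_0$ vanishes, since $\re h_{N'}=O(|h|^2)$ on $M$.
\end{proof}

Let $\cQ$ be the space of operators $q=\sum_{|\alpha|=2}q_\alpha L^\alpha$ with constant coefficients. For $\psi\in\cO_c^e$ consider the $\cR$-module
\[
\Gamma(\psi)=\{(q,a)\in\cR\otimes(\cQ\oplus\C^e):\ q|\psi|^2+a\cdot\bar\psi\in\A\}
\]
and the vector space $\Gamma_0(\psi)=\Gamma(\psi)\cap(\cQ\oplus\C^e)$ of its constant elements.

\begin{defi}\label{def:model}
A map $\psi\in\cO_c^e$ with $e\le n$ is a \emph{model} of degree $D$, where $D\ge2$ is an integer, if
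\begin{enumerate}[\rm(1)]
\item $\sigma(\psi,p)\ge D$ for all $p\in\HH$,
\item $L^\alpha|\psi|^2\in\A$ for $|\alpha|>D$, and
\item $\Gamma(\psi)$ has corank at most $n$ in $\cR\otimes(\cQ\oplus\C^e)$.
\end{enumerate}
A model is \emph{critical} if $D=2$ and $\Gamma_0(\psi)$ has codimension at most $n$ in $\cQ\oplus\C^e$. It is \emph{reduced} if no nontrivial linear combination of its components is a polynomial.
\end{defi}

Models and critical models are preserved by Heisenberg translations, by unitary transformations of $\C^e$, and by deleting a polynomial component. Hence every nonpolynomial model gives rise to a reduced one with $e\ge1$.

\begin{prop}\label{prop:eq}
Suppose that $\sigma=\sigma(h,0)<\infty$. Let $\psi$ be a tangent map of $h$, and let $\psi^\perp$ be its component in $V^\perp\cong\C^{N'-N}$. Then $\psi-\psi^\perp$ is a polynomial, and the following hold.
\begin{enumerate}[\rm(a)]
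\item If $\sigma\ge2$, then $\psi^\perp$ is a model of degree $\lfloor\sigma\rfloor$, which is critical if $\sigma=2$.
\item If $\sigma<2$, then $|\psi^\perp|^2$ is a locally uniform limit on $\HH$ of functions $2\re(g_j+\bar z\cdot f_j)$. Here $f_j,g_j$ are holomorphic near any given compact subset of $\overline\U$ for large $j$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: Orders of sequences.} We say that a sequence $(a_j)$ of smooth functions of $(z,t)$ has \emph{order} $b$ if
\[
\partial^\gamma a_j=O\big(r_j^{b+[\gamma]-\eta}\big)\quad\text{locally uniformly, for all $\gamma$ and all $\eta>0$,}
\]
and that it is \emph{tempered} if it has some order. Orders add under multiplication, and a smooth function of a locally bounded sequence of order $0$ has order $0$. Bounded sequences of polynomials of bounded degree are tempered. A sequence of positive order tends to zero in $C^\infty_{\rm loc}$. A sequence of order $b\le0$ differs by $o(1)$ from its Taylor polynomials at $0$ of weight at most $-b$.

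The hypersurface $M_j=\Lambda_j^{-1}(M)$ is a graph $\im w=\phi_j(z,t)$, where $(\phi_j)$ has order $-2$ and $\phi_j\to|z|^2$ in $C^\infty_{\rm loc}$. We use $(z,t)$ as coordinates on $M_j$. Its $(1,0)$ vector fields
\[
L_{(j),k}=\partial_{z_k}+\frac{i\partial_{z_k}\phi_j}{1-i\partial_t\phi_j}\,\partial_t
\]
converge to $L_k$. They and their conjugates raise orders by one. By Proposition~\ref{prop:blow}(b), $P_j|_{M_j}$ has order $0$ and tends to $0$. Expanding $\rho'(P_j+\eps_j\psi_j)=0$, we obtain on $M_j$
\begin{equation}\label{eq:main}
|\psi_j|^2+A_j\cdot\bar\psi_j+\bar A_j\cdot\psi_j+B_j=o(1)
\end{equation}
locally uniformly. Here $A_j=\eps_j^{-1}\rho'_{\bar Z'}(P_j)$ has order $-\sigma$, and $B_j=\eps_j^{-2}\rho'(P_j)$ has order $-2\sigma$.

\emph{Step 2: Passing to the limit.} Let $\cP_j=\sum_{|\alpha|\le k}c_{j,\alpha}L_{(j)}^\alpha$ have tempered coefficients which converge in $C^\infty_{\rm loc}$, and let $\cP$ be the limit operator. We claim that
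\begin{equation}\label{eq:limit}
\cP_jA_j\to a\text{ locally uniformly}\quad\Longrightarrow\quad\cP|\psi|^2+a\cdot\bar\psi\in\A .
\end{equation}
Since $\cP_j(A_j\cdot\bar\psi_j)=(\cP_jA_j)\cdot\bar\psi_j$, the distribution in question is the limit of $-\cP_j(\bar A_j\cdot\psi_j+B_j)$. Let $(\mathsf D_{(j)},\bar L_{(j)})$ be the frame on $M_j$ dual to $(dZ,d\bar z)$. Its members commute, and the $L_{(j),k}$ are combinations of the fields $\mathsf D_{(j)}$ with tempered coefficients. Therefore $\cP_j(\bar A_j\cdot\psi_j+B_j)$ is a finite combination, with tempered coefficients, of $1$ and of the components of the derivatives $\mathsf D_{(j)}^\gamma\psi_j$. These are convergent sequences of CR distributions. Thus $\bar L_{(j)}^\beta$ acts only on the coefficients, and it makes their orders positive once $|\beta|$ is large. This proves \eqref{eq:limit}.

The sequences $\eps_jA_j$ and $\eps_jr_j^{-1}L_{(j),k}A_j$ have order $0$, and they converge to $e_{N'}$ and to the columns of $T_0$, which form a basis of $V$. We apply \eqref{eq:limit} to $\cP_j=\eps_j$ and $\cP_j=\eps_jr_j^{-1}L_{(j),k}$, for which $\cP=0$. It gives $v\cdot\bar\psi\in\A$ for all $v\in V$. By Lemma~\ref{lem:hyper}, $\psi-\psi^\perp$ is a polynomial.

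\emph{Step 3: Proof of {\rm(a)}.} We have $\dim V^\perp\le n$, and condition (1) of Definition~\ref{def:model} is Proposition~\ref{prop:blow}(c). Condition (2) follows from \eqref{eq:limit}, because $L^\alpha_{(j)}A_j\to0$ for $|\alpha|>\sigma$.

For $|\alpha|=2$, Cramer's rule and the basis of $V$ found in Step 2 provide sequences $b^\alpha_{j,k}$ of order $0$ such that
\[
\cP_j^\alpha=L^\alpha_{(j)}+r_j\sum_{k=1}^nb^\alpha_{j,k}L_{(j),k}+r_j^2b^\alpha_{j,0}\qquad\text{satisfies}\qquad\cP_j^\alpha A_j\in V^\perp .
\]
Note that $\cP^\alpha_j\to L^\alpha$. The matrix with rows $\cP_j^\alpha A_j$ has order $2-\sigma$. It therefore equals $S_j+o(1)$, where $S_j$ is polynomial of bounded degree, and constant if $\sigma=2$.

Among the maximal square submatrices of $(I\mid S_j)$ choose one, $N_j$, whose determinant has the largest norm as a polynomial. The entries of
\[
\|\det N_j\|^{-1}\operatorname{adj}(N_j)\,(I\mid S_j)
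\]
are zero or, up to sign, normalized maximal minors, so they are bounded. Along a subsequence, $N_j$ occupies fixed columns and these matrices converge. In those columns the limit is a nonzero polynomial times the identity, so its $\dim\cQ$ rows are independent over $\cR$. If a row $(q,a)$ is the limit of the rows $(q_j,a_j)$, then \eqref{eq:limit} for $\cP_j=\sum_\alpha q_{j,\alpha}\cP^\alpha_j$ shows that $(q,a)\in\Gamma(\psi^\perp)$. Hence this module has corank at most $\dim V^\perp\le n$. If $\sigma=2$, the rows are constant.

\emph{Step 4: Proof of {\rm(b)}.} The first steps of the Chern--Moser normalization \cite{ChM} at $p_j$ provide maps
\[
\Theta_j=\big(C_jz+r_jF_j,\ c_jw+G_j+r_jG'_j\big)\longrightarrow\mathrm{id}
\]
with $\delta\circ\Lambda_j\circ\Theta_j=O(r_j^4)$ locally uniformly on $\HH$. Here $F_j,G_j,G_j'$ are bounded sequences of weighted homogeneous holomorphic polynomials of weights $2,2,3$. Fix $\eta>0$ with $2\sigma<4-\eta$, and add $r_j^{2-\eta}\bi$ to $\Theta_j$. Then $\Lambda_j\circ\Theta_j$ maps any given compact subset of $\overline\U$ into $\Omega$ for large $j$. By Lemma~\ref{lem:transv}, $\rho'\circ h\circ\Lambda_j\circ\Theta_j=o(\eps_j^2)$ on $\HH$.

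Consequently \eqref{eq:main} holds on $\HH$ itself, with $\psi_j\circ\Theta_j$ and $P_j\circ\Theta_j$ in place of $\psi_j$ and $P_j$, and with the same orders. As $\sigma<2$, we may replace $A_j$ and $B_j$ by polynomials of weights at most $1$ and $3$. A real polynomial in $(Z,\bar Z)$ of weight at most $3$ has the form $2\re(g+\bar z\cdot f)$. This applies to $B_j$, and by Proposition~\ref{prop:blow}(c) also to $|\psi-\psi^\perp|^2$, which proves (b).
\end{proof}

\section{Liouville theorems and the proof of Theorem~\ref{thm:main}}

In Sections \ref{ss:low}--\ref{ss:crit}, all rescalings $\Lambda_{p,r}$ refer to $\HH$.

\subsection{The case $\sigma<2$}\label{ss:low}
Here we use the maximum principle along a direction in which a second derivative of $\psi$ vanishes.

\begin{prop}\label{prop:low}
Let $1<\sigma<2$ and $e\le n$. If $\psi\in\cO_c^e$ has the properties stated in Proposition~\ref{prop:blow}{\rm(d)} and Proposition~\ref{prop:eq}{\rm(b)}, then $\psi$ is affine.
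\end{prop}

\begin{proof}
Put $U_j=2\re(g_j+\bar z\cdot f_j)-|\psi|^2$, and let $X_j$ be the complex Hessian of $U_j/y$. We take eigenvalues with respect to the metric $\mathfrak g$ given by the complex Hessian of $-\log y$.

To compute at the point $p+r^2\bi$, we pull back to the unit ball by
\[
\Phi(z,w)=\Lambda_{p,r}\Big(\frac z{1-w},\ i\,\frac{1+w}{1-w}\Big).
\]
Then $\mathfrak g$ becomes the complex Hessian of $-\log(1-|Z|^2)$. The function $G=(U_j/y)\circ\Phi$ satisfies
\[
(1-|Z|^2)G=r^{-2}|1-w|^2\,U_j\circ\Phi=2\re(g'+\bar Z\cdot f')-|\psi'|^2,
\]
where $f',g'$ are holomorphic and $\psi'=r^{-1}(1-w)\,\psi\circ\Phi$. Let $G_k$ be the part of $G$ of bidegree $(k,k)$ at $0$, and let $\psi'_k$ be the part of $\psi'$ of degree $k$. Then $G_1$ is the form $X_j$ at the center, and
\begin{equation}\label{eq:G2}
G_2=|Z|^2G_1-|\psi'_2|^2 .
\end{equation}

Let $v\in\C^N$ be a unit vector with $|v_N|<1$. The mean of $(1-|Z|^2)G$ over the circle $\{e^{i\theta}v\}$ equals $G_1(v)-\sum_{k\ge2}|\psi_k'(v)|^2$. It tends to zero, since $U_j\to0$ locally uniformly on $\HH$. A Hermitian form is controlled by its values on the unit vectors with $|v_N|\le1/2$. Hence $X_j$ converges locally uniformly on $\U$ to a form $X$, which at the center is given by
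\begin{equation}\label{eq:X}
X(v,v)=\sum_{k\ge2}|\psi'_k(v)|^2\qquad(|v|=1,\ |v_N|<1).
\end{equation}
So $X\ge0$. Adding an affine map to $\psi$ changes $\psi'$ by an affine map. Therefore Proposition~\ref{prop:blow}(d) shows that the largest eigenvalue $\lambda$ of $X$ satisfies $\lambda\le Cy^{\sigma-1}$.

Fix $\theta\in(\sigma-1,1)$ and put $b=y^{1/2}+\re(1-iw)^\theta$. Then $-b$ is strictly plurisubharmonic, $b\ge c|1-iw|^\theta$, and $|1-iw|\ge1+y+|z|^2$. Hence $\lambda/b\to0$ as $Z$ leaves every compact subset of $\U$. Suppose that $\lambda\not\equiv0$, and let $\lambda_j$ be the largest eigenvalue of $X_j$. Then $\lambda_j/b$ has local maxima $\kappa_j\to\kappa>0$ at points $Z_j$ in a fixed compact subset of $\U$.

Use the above coordinates centered at $Z_j$, and let $v$ be a unit eigenvector for $\lambda_j(Z_j)$. Since $e<N$, there is a unit vector $v'$ with $\partial_v\partial_{v'}\psi'_2=0$. The function
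\[
\vartheta(\tau)=\frac{X_j(v,v)}{\mathfrak g(v,v)}\Big|_{\tau v'},\qquad\tau\in\C,
\]
is at most $\kappa_j\,b\circ\Phi(\tau v')$ near $\tau=0$, with equality at $0$. Thus $\partial_\tau\partial_{\bar\tau}\vartheta(0)\le-c<0$, with $c$ independent of $j$.

On the other hand, put $a=|\langle v,v'\rangle|^2$. By \eqref{eq:G2}, applying $\partial_\tau\partial_{\bar\tau}$ to the numerator of $\vartheta$ at $0$ gives $(1+2a)\lambda_j+X_j(v',v')$. The denominator is $1+(1+a)|\tau|^2+O(|\tau|^4)$. Hence
\[
\partial_\tau\partial_{\bar\tau}\vartheta(0)=a\lambda_j+X_j(v',v')\ge-o(1),
\]
a contradiction. So $X=0$. By \eqref{eq:X}, $\psi'$ is affine, and then so is $\psi$.
\end{proof}

\subsection{Models which are smooth somewhere}

\begin{prop}\label{prop:alg}
A model which is smooth on a nonempty open subset of $\HH$ is a polynomial.
\end{prop}

\begin{proof}
Otherwise there is such a model $\psi$, of degree $D$, which is reduced with $e\ge1$.

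\emph{Step 1: $\psi$ is rational.} Consider the analytic set of pairs $(Q,[c])$, where $Q$ is a hyperplane meeting $\U$ and $[c]\in\PP^{e-1}$, such that $c\cdot\psi$ is a polynomial of degree at most $D$ on $Q$. By Lemma~\ref{lem:hyper} its fibers over $\PP^{e-1}$ have dimension at most one. Its dimension is thus at most $e<N$, and a generic hyperplane does not occur in it. This means that the vectors $L^\alpha\psi$, $|\alpha|>D$, have rank $e$ over $\cO(\U)[\zeta]$.

For $|\alpha|>D$ let $G_\alpha=L^\alpha|\psi|^2\in\A$. Where $\psi$ is smooth we have $G_\alpha=L^\alpha\psi\cdot\bar\psi$. By boundary uniqueness, the rows $(L^\alpha\psi,G_\alpha)$ also have rank $e$. So there is a unique vector $\xi$ over the field of fractions with $G_\alpha=L^\alpha\psi\cdot\xi$ for all $|\alpha|>D$. Applying $L_k$ gives $L^\alpha\psi\cdot L_k\xi=0$, and hence $L_k\xi=0$. Since $\xi=\bar\psi$ on an open subset of $\HH$, Lemma~\ref{lem:rat} shows that $\psi$ is rational, and that
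\begin{equation}\label{eq:polar}
L^\alpha\psi(Z,\zeta)\cdot\overline{\psi(W)}=G_\alpha(Z,\zeta)\qquad\big(|\alpha|>D,\ W=(\bar\zeta,\bar\omega),\ Z\in Q_W\cap\U\big).
\end{equation}

\emph{Step 2: The poles lie on tangent hyperplanes.} Let $\{g=0\}$, with $g$ irreducible, be a component of the polar set of $\psi$ in $\C^N$. Let $Y$ be its closure in $\PP^N$, let $m\ge1$ be the order of the pole, and put $\pi=g^m\psi$. The smooth points of $\{g=0\}\setminus\overline\U$ at which $\pi$ is regular and nonzero form a nonempty $n$-dimensional manifold $Y^\circ$. Multiplying \eqref{eq:polar} by $\overline{g(W)}{}^m$, we find that
\begin{equation}\label{eq:res}
\langle\psi,\pi(W)\rangle\text{ is a polynomial of degree at most $D$ on $Q_W$ for all }W\in Y^\circ .
\end{equation}

Since $e-1<n$, the map $[\pi]\colon Y^\circ\to\PP^{e-1}$ takes some value $[c]$ on an infinite set $\mathcal C$. Write $\langle\psi,c\rangle=a/b$ with coprime polynomials $a,b$. As $\langle\pi,c\rangle\neq0$ on $\mathcal C$, the polynomial $g$ divides $b$. By \eqref{eq:res}, $a$ vanishes on $Y\cap Q_W\cap\C^N$ for $W\in\mathcal C$. Thus the varieties $Y\cap Q_W$, $W\in\mathcal C$, which have pure dimension $N-2$, all lie in one variety of that dimension: the part of $Y$ which is at infinity or on which $a=0$.

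Infinitely many of them are therefore equal to the same variety $\Sigma$. Being contained in two distinct hyperplanes, $\Sigma$ is a linear space. The set $Y\setminus\Sigma$ misses infinitely many members of the pencil of hyperplanes through $\Sigma$. So the projection from $\Sigma$ is constant on it, and $Y$ is a member of this pencil. The points $W$ for which $Q_W$ belongs to the pencil form a line. This line contains infinitely many points of $\mathcal C$, and hence lies in $Y$. We conclude that $Y=Q_{W_0}$ with $W_0\in Q_{W_0}$, so that $Y$ is the complex tangent hyperplane at a point $W_0\in\HH$.

\emph{Step 3: Such poles do not occur.} After a Heisenberg translation, $W_0=0$ and $g=w$. By Step 2 no other polar component passes through $0$, so $\pi=w^m\psi$ is holomorphic near $0$. Let $\pi_0$ be the lowest nonzero homogeneous part of $\pi(z,0)$, and let $\nu$ be its degree. The expansion of $\partial_w^K(\psi\circ\Lambda_{0,r})$ in powers of $r$ has a nonzero term of degree $\nu-2m$. Since $\sigma(\psi,0)\ge D$, \eqref{eq:deriv} forces
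\[
\nu-2m\ge D .
\]
Now take a unit vector $v$ with $\pi_0(v)\ne0$, and apply \eqref{eq:res} to $W=(\tau v,0)$ for small $\tau>0$. It shows that
\[
\lambda\mapsto\lambda^{-m}\big\langle\pi(\lambda v,2i\tau\lambda),\ \tau^{-\nu}\pi(\tau v,0)\big\rangle
\]
is a polynomial of degree at most $D$. So is its limit as $\tau\to0$, whose lowest term is $|\pi_0(v)|^2\lambda^{\nu-m}$. Hence $\nu-m\le D$, which contradicts $m\ge1$. Thus $\psi$ has no poles and is a polynomial, contrary to our assumption.
\end{proof}

\subsection{The case $\sigma>2$}
We find smooth points of a model by blowing up a second time.

\begin{prop}\label{prop:high}
A model $\psi$ with $\sigma(\psi,p)>2$ for some $p\in\HH$ is a polynomial.
\end{prop}

\begin{proof}
Since $\dim\cQ\ge n$, the module $\Gamma(\psi)$ contains $e$ independent elements $(q_i,a_i)$. Put $v_i=q_i\psi+a_i$. There is a nonempty open set $O\subset\HH$ on which $\sigma(\psi,\cdot)>2$, the $(q_i,a_i)$ are pointwise independent, and the continuous vectors $v_1,\dots,v_e$ have constant rank $k$. By Proposition~\ref{prop:alg}, it is enough to show that $\sigma(\psi,p)=\infty$ for all $p\in O$.

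Suppose that this fails at $p$, which we translate to $0$. Let
\[
\psi_\infty=\lim\psi_j,\qquad\psi_j=\eps_j^{-1}(\psi\circ\Lambda_j-P_j),
\]
be a tangent map of $\psi$ at $0$, and let $E$ be the span of the $v_i(0)$.

On $O$ we have $v_i\cdot\bar\psi=q_i|\psi|^2+a_i\cdot\bar\psi$, as one sees by approximating $\psi$ by its vertical translates. The right side and the components of $v_i$ belong to $\A$. Hence there is $l$, independent of $j$, such that $(v_i\circ\Lambda_j)\cdot\bar\psi_j$ is annihilated on $\Lambda_j^{-1}(O)$ by all $\bar L^\beta$ with $|\beta|>l$. In the limit, $v_i(0)\cdot\bar\psi_\infty\in\A$. By Lemma~\ref{lem:hyper}, the component of $\psi_\infty$ in $E$ is a polynomial. In particular $k<e$.

After a constant linear recombination of the $(q_i,a_i)$, the vectors $v_1(0),\dots,v_k(0)$ form a basis of $E$, and $v_{k+1}(0)=0$. Let $q\in\cQ$ be obtained by freezing the coefficients of $q_{k+1}$ at $0$. It is nonzero, since otherwise $a_{k+1}(0)$ would vanish too. By boundary uniqueness, $v_1\wedge\dots\wedge v_{k+1}=0$ on $\U$, where we put $\zeta=\bar z$. This is a polynomial equation
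\[
F(Z,\bar z,\cL\psi)=0,\qquad\cL\psi=(L^\alpha\psi)_{|\alpha|=2}.
\]
On compact subsets of $\U$ we have
\[
(\cL\psi)\circ\Lambda_j=r_j^{-2}\cL P_j+\eps_jr_j^{-2}\cL\psi_j\longrightarrow\cL\psi(0),\qquad\eps_jr_j^{-2}\to0 .
\]
We expand $F$ to first order in its last argument about $r_j^{-2}\cL P_j$, and divide by $\eps_jr_j^{-2}$. This shows that
\[
v_1(0)\wedge\dots\wedge v_k(0)\wedge q\psi_\infty
\]
is a locally uniform limit of polynomials in $(Z,\bar z)$ of bounded degree. So if $f$ denotes the component of $\psi_\infty$ in $E^\perp$, then $qf$ is a polynomial in $(Z,\zeta)$. Its part of degree two in $\zeta$ is $-4\big(\sum q_\alpha\zeta^\alpha\big)\partial_w^2f$. Hence $\psi_\infty$ is polynomial in $w$, contrary to Proposition~\ref{prop:blow}(a) and (c).
\end{proof}

\subsection{The case $\sigma=2$}\label{ss:crit}
The second derivatives $\cL\psi$ need no longer be continuous, so we cannot work at a boundary point of constant rank. The next lemma is a substitute. We write $\nabla^2$ for the holomorphic Hessian in $Z$.

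\begin{lem}\label{lem:env}
Let $\Phi\in\cO_c^d$ with $d\le n$. Suppose that at a generic point of $\U$ the linear relations among $\nabla^2\Phi_1,\dots,\nabla^2\Phi_d$ are spanned by a single vector $\xi$ with $\xi_1=1$. Then on a neighborhood in $\overline\U$ of some $p\in\HH$ there is a continuous map $\xi'$ with $\xi'_1=1$ which satisfies $\xi'\cdot\nabla^2\Phi=0$ in the interior.
\end{lem}

\begin{proof}
Near a generic point $Z_0=(z_0,w_0)$ the map $\xi$ is holomorphic of constant rank $l\le d-1\le N-2$. If $l=0$, then $\xi$ is constant and we are done. Otherwise put $\hat\Phi=(\Phi,Z,1)$, and complete $\xi$ to the unique holomorphic map $\hat\xi$ near $Z_0$ for which
\[
F(Z,u)=\hat\xi(u)\cdot\hat\Phi(Z)
\]
vanishes to third order on the diagonal $Z=u$. The function $F$ is defined for all $Z\in\overline\U$ and all $u$ near $Z_0$. If $\partial_v\xi(u)=0$, then $\partial_v\hat\xi(u)\cdot\hat\Phi$ is an affine function vanishing to second order at $u$, so $\partial_v\hat\xi(u)=0$. Thus $\hat\xi$ is constant on the fibers of $\xi$.

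Write $F(Z,u)=C(Z-u)+\cdots$ at $(Z_0,Z_0)$, with a cubic form $C$. Differentiating $\xi\cdot\nabla^2\Phi=0$ gives $\partial_v\xi\cdot\nabla^2\Phi=-\nabla^2\partial_vC$ at $Z_0$. Since the relation is unique and $\xi_1=1$, it follows that $\partial_vC=0$ exactly if $\partial_v\xi(Z_0)=0$.

From now on we restrict $u$ to a small $l$-dimensional affine slice $\Sigma$ through $Z_0$ which is transversal to the fibers of $\xi$. Let $u(Z)$ be the local retraction onto $\Sigma$ along these fibers. No nonzero direction in $\Sigma$ annihilates the restriction of $C$ to $T\Sigma$. We can therefore choose $l$ second order $u$-derivatives $F_1,\dots,F_l$ of $F$ such that
\[
J=\det\partial_u(F_1,\dots,F_l)
\]
does not vanish at $(Z_0,Z_0)$. The set $\{F_1=\dots=F_l=0,\ J\ne0\}\subset\U\times\Sigma$ is a complex manifold. Let $\mathcal Y$ be its component through $(Z_0,Z_0)$. Near this point $\mathcal Y$ is the graph of $u(Z)$, so $\nabla^2_ZF=0$ on all of $\mathcal Y$.

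Let $S$ be an irreducible component through $Z_0$ of
\[
\{Z\in\U:\ w=w_0,\ F_1(Z,Z_0)=\dots=F_l(Z,Z_0)=0\}.
\]
It is bounded and has dimension at least $N-1-l\ge1$. By the maximum principle there is $p\in\overline S\cap\HH$ with $J(p,Z_0)\neq0$. The set $S^\circ=\{Z\in S:J(Z,Z_0)\ne0\}$ is connected, so $S^\circ\times\{Z_0\}\subset\mathcal Y$.

The $F_i$ depend on $Z$ only through $\hat\Phi(Z)$, and they do so linearly. By the implicit function theorem, their common zeros near $(p,Z_0)$ are given by $u=\Upsilon(\hat\Phi(Z))$, with $\Upsilon$ holomorphic near $\hat\Phi(p)$. The part of this graph over the intersection of $\U$ with a small ball about $p$ is connected and meets $S^\circ\times\{Z_0\}$. So it lies in $\mathcal Y$, and $\xi'=\xi\circ\Upsilon\circ\hat\Phi$ has the required properties.
\end{proof}

\begin{prop}\label{prop:crit}
Every critical model is a polynomial.
\end{prop}

\begin{proof}
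Let $\psi$ be a nonpolynomial critical model with $e$ minimal. It is reduced, and $\sigma(\psi,\cdot)\equiv2$ by Proposition~\ref{prop:high}.

We first check that every tangent map $\psi_\infty=\lim\psi_j$ of $\psi$ is again a critical model. The $P_j$ have weight at most $2$. So for $|\alpha|=3$ we have $L^\alpha P_j=0$, and
\[
L^\alpha|\psi_j|^2=\eps_j^{-2}L^\alpha|\psi\circ\Lambda_j|^2-\eps_j^{-1}L^\alpha\psi_j\cdot\bar P_j
\]
lies in a fixed space $\A_k$. Similarly, for $(q,a)\in\Gamma_0(\psi)$ the vector $a_j=\eps_j^{-1}(qP_j+r_j^2a)$ is constant, and $q|\psi_j|^2+a_j\cdot\bar\psi_j$ lies in a fixed $\A_k$. The pairs $(q,a_j)$ form a subspace of the same dimension as $\Gamma_0(\psi)$, and any limit of these subspaces is contained in $\Gamma_0(\psi_\infty)$. This proves the claim. By minimality of $e$, \emph{every tangent map of $\psi$ is reduced}.

By Lemma~\ref{lem:hyper}, $\Gamma_0(\psi)$ contains no nonzero element of the form $(0,a)$. It is therefore the graph of a linear map on a subspace $\cD\subset\cQ$ with $e+\operatorname{codim}\cD\le n$. Adding a quadratic polynomial map $R(z)$ to $\psi$ preserves all the properties listed so far, and it replaces $(q,a)$ by $(q,a-qR)$. We may thus assume that $q|\psi|^2\in\A$ for all $q\in\cD$.

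\emph{Case 1: The vectors $q\psi$, $q\in\cD$, have rank $e$ over $\cO(\U)[\zeta]$.} Choose $q_1,\dots,q_e\in\cD$ with $\Delta=\det(q_i\psi)\ne0$, and define $\xi$ by $q_i\psi\cdot\xi=q_i|\psi|^2$. Let $\cP$ be one of the operators $q_i$ or $L_kq_i$, let $l\in\{2,3\}$ be its order, and let $s<2$ be close to $2$. For $p=(z_p,w_p)\in\HH$ put $P_p=\psi(p)+T_p(z-z_p)$. Then
\[
\cP|\psi-P_p|^2=\cP|\psi|^2-\cP\psi\cdot\bar P_p
\]
lies in a fixed space $\A_k$. We pull it back by $\Lambda_{p,r}$ and apply \eqref{eq:eval} and \eqref{eq:first}. Together with \eqref{eq:deriv}, this gives
\begin{equation}\label{eq:gain}
\cP|\psi|^2-\cP\psi\cdot\overline{\psi(p)}=O(r^{2s-l}),\qquad\cP\psi=O(r^{s-l})
\end{equation}
at $(Z,\zeta)=(p+r^2\bi,\bar z_p)$, locally uniformly in $p$.

Consider the determinant with rows $(\cP\psi,\cP|\psi|^2)$ for $\cP=q_1,\dots,q_e,L_kq_i$. After a column operation, \eqref{eq:gain} bounds it by $Cr^{(e+2)s-2e-3}$. This tends to zero for $s$ close to $2$, so the determinant vanishes by boundary uniqueness. Hence $L_kq_i\psi\cdot\xi=L_kq_i|\psi|^2$ for all $i$ and $k$, and therefore $L_k\xi=0$. By Lemma~\ref{lem:rat}, $\xi=\Xi(\zeta,w-2iz\cdot\zeta)$ with $\Xi$ rational.

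Cramer's rule and \eqref{eq:gain} also give
\[
\Delta\cdot\big(\xi-\overline{\psi(p)}\big)=O(r^{(e+1)s-2e})\longrightarrow0 .
\]
If $\Xi(\bar p)\neq\overline{\psi(p)}$ at some $p\in\HH$ such that $\Xi$ is regular at $\bar p$, then boundary uniqueness yields $\Delta=0$. So $\psi$ is rational. It is then smooth on an open subset of $\HH$, which contradicts $\sigma(\psi,\cdot)\equiv2$.

\emph{Case 2: The rank is less than $e$.} Let $R_1(z),\dots,R_c(z)$ be a basis of the quadratic forms annihilated by $\cD$, so that $e+c\le n$. Fix $Z\in\U$. The assumption says that the Hessians at $Z$ of $\psi^1,\dots,\psi^e,R_1,\dots,R_c$ become linearly dependent on each hyperplane $\{(v,2iv\cdot\zeta):v\in\C^n\}$. A nonzero quadratic form vanishes on at most two hyperplanes, these hyperplanes depend on $n$ parameters, and $e+c-1<n$. Hence the Hessians themselves are linearly dependent.

Choose a minimal subfamily which is dependent at every point. It contains a component of $\psi$, which we list first, and Lemma~\ref{lem:env} applies to it. Taking the $ww$-entries of the Hessians, we obtain $p\in\HH$ and a continuous $\C^e$-valued map $\xi''$ near $p$ with $\xi''(p)\ne0$ and $\xi''\cdot\partial_w^2\psi=0$. Since $\partial_w^2P_j=0$, a tangent map at $p$ satisfies $\xi''(p)\cdot\partial_w^2\psi_\infty=0$. By Proposition~\ref{prop:blow}(c) it is not reduced, a contradiction.
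\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\sigma=\sigma(h,p)$ is finite for some $p\in M$. Then $h$ is not constant near $p$, and $\sigma>1$. Let $\psi$ be a tangent map of $h$ at $p$. By Propositions~\ref{prop:blow} and \ref{prop:eq}, the map $\psi^\perp$ is not a polynomial, and it has $N'-N\le n$ components. This contradicts Proposition~\ref{prop:low} if $\sigma<2$, Proposition~\ref{prop:crit} if $\sigma=2$, and Proposition~\ref{prop:high} if $\sigma>2$. Hence $\sigma(h,\cdot)\equiv\infty$, so the one-sided holomorphic extension of $h$ is smooth up to $M$.
\end{proof}

\section{Singular maps and the proof of Theorem~\ref{thm:sing}}

For $p\in\partial\B^N$ and $0<\tau<1$, consider the automorphism of $\B^N$ which, in unitary coordinates with $p=(0,1)$, is given by
\[
\varphi_{p,\tau}(z,w)=\Big(\frac{\sqrt{1-\tau^2}\,z}{1-\tau w},\ \frac{\tau-w}{1-\tau w}\Big).
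\]
We need three elementary properties. First, $\varphi_{p,\tau}$ is holomorphic and bounded, uniformly in $\tau$, on the ball of radius $1+(1-\tau)/2$. Its norm in $C^k(\overline{\B^N})$ is therefore $O((1-\tau)^{-k})$. Second, as $\tau\to1$ it converges to $p$ with all derivatives on compact subsets of $\overline{\B^N}\setminus\{p\}$. Third, the derivative of order $k+1$ of $\theta\mapsto\varphi_{p,\tau}(e^{i\theta}p)$ at $0$ has norm comparable to $(1-\tau)^{-k-1}$ for $\tau$ close to $1$.

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
We may assume that $E\neq\emptyset$. Choose distinct points $p_j\in\partial\B^N\setminus E$ whose set of accumulation points is $E$. Choose real cutoff functions $\chi_j\in C_c^\infty(\C^N)$, equal to $1$ near $p_j$, with pairwise disjoint supports whose diameters tend to zero. Put
\[
\varphi_j=\varphi_{p_j,\tau_j},\qquad\eps_j=(1-\tau_j)^{k+1/2},
\]
regard $\varphi_j$ as a map into $\C^N\subset\C^{N'-N}$, and define
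\[
f=\sum_j\eps_j\varphi_j,\qquad g=\sum_j\eps_j(1-\chi_j)\varphi_j,\qquad b=\sum_j\eps_j^2\chi_j^2 .
\]
If the $\tau_j$ are close enough to $1$, these series converge in $C^k(\overline{\B^N})$, $C^\infty(\overline{\B^N})$ and $C_c^\infty(\C^N)$, respectively, and their sums are as small as we wish. Using a continuous extension operator, we extend $g$ to a small compactly supported smooth map on $\C^N$.

The supports of the $\chi_j$ are disjoint, and $|\varphi_j|=1$ on the sphere. Hence
\[
|f-g|^2=\Big|\sum_j\eps_j\chi_j\varphi_j\Big|^2=b\qquad\text{on }\partial\B^N .
\]
Thus $H(Z)=(Z,f(Z))$ maps the sphere into the zero set of
\[
\rho'(Z,W)=|Z|^2+|W-g(Z)|^2-b(Z)-1 .
\]
This function is $C^\infty$-close to $|Z|^2+|W|^2-1$ on the ball of radius $2$, and it is positive outside that ball. So $\Omega'=\{\rho'<0\}$ is a smoothly bounded strictly convex domain close to the unit ball. The maximum principle for the strictly plurisubharmonic function $\rho'\circ H$ shows that $H(\B^N)\subset\Omega'$. Hence $H$ is proper, and being a graph, it is a $C^k$ embedding of $\overline{\B^N}$.

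The sum $f-g=\sum\eps_j\chi_j\varphi_j$ is locally finite outside $E$, so $H$ is smooth there. Near $p_j$ we have $f-g=\eps_j\varphi_j$, which has a tangential derivative of order $k+1$ of size $(1-\tau_j)^{-1/2}\to\infty$. Since $g$ is smooth and the $p_j$ accumulate at every point of $E$, the map $H|_{\partial\B^N}$ is not of class $C^{k+1}$ near any of these points.
\end{proof}

\section{Applications to holomorphic maps}

\begin{proof}[Proof of Corollary~\ref{cor:proper}]
The map extends to a H\"older continuous map on $\overline\Omega$. By properness, its boundary values form a CR map $\partial\Omega\to\partial\Omega'$. The proof of Theorem~\ref{thm:main} shows that its order of regularity is infinite at every boundary point, which is the assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:analytic}]
By Theorem~\ref{thm:main}, $h$ is smooth. Pinchuk and Sukhov \cite[Theorem 1.1]{PS} proved that a smooth CR map between real-analytic strictly pseudoconvex hypersurfaces of $\C^N$ and $\C^{N'}$, $2\le N\le N'<2N$, extends holomorphically to a neighborhood of the source. A smooth CR map between spheres is rational by Forstneri\v c's theorem \cite[Theorem 1.4]{Fo}.
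\end{proof}

\end{document}
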